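\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\ep}{\hfill$\Box$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathbf k}
\newcommand{\pal}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\begin{center}
{\LARGE Frobenius Manifolds And Completeness\\[2mm] Of The Virasoro Constraints}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The partition function of a semisimple Frobenius manifold with large monodromy group is shown to satisfy no algebraic differential identities other than the consequences of the Virasoro constraints. The identities may be nonlinear, may involve infinitely many couplings and may have arbitrary holomorphic coefficients. They must have finite order and degree and be polynomial in the string coupling constant. The theorem applies to every smooth projective variety of dimension at least two with convergent semisimple quantum cohomology. For linear identities it applies in every dimension.
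\end{abstract}

\section{Introduction}

The correlators of a 2D topological field theory coupled to gravity are encoded in its partition function
\begin{equation}
Z=e^{\F},\qquad \F=\sum_{g\ge0}\epsilon^{2g-2}\F_g(T),
\end{equation}
which depends on the couplings $T^{\al,p}$, $1\le\al\le n$, $p\ge0$. A rule relating the correlators uniformly in the genus is a differential equation for $Z$. In pure gravity one has the KdV equations \cite{Wi,Ko}, and in the ADE models one has the $\mathcal W$-constraints \cite{AvM,BM}. The equations common to all semisimple models are the Virasoro constraints
\begin{equation}\label{vir}
L_mZ=0,\qquad m\ge-1.
\end{equation}

For quantum cohomology (\ref{vir}) was conjectured by Eguchi, Hori and Xiong \cite{EHX} and by S.~Katz, and proved in genus zero in \cite{LT}. Dubrovin and Zhang \cite{DZ1} constructed the $L_m$ for every Frobenius manifold and proved (\ref{vir}) up to genus one in the semisimple case. Givental \cite{Gi1} and Teleman \cite{Te} settled the semisimple case in all genera, and Okounkov and Pandharipande \cite{OP} settled the case of curves. A proof for all smooth projective varieties has recently been proposed in \cite{LW}; it is not used here.

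This paper is about the converse question: {\it what else does $Z$ satisfy?} The problem of describing the identities among the correlators is the point of departure of \cite{DZ1}. The Virasoro constraints only remove descendents of the unity. Bakalov and Milanov \cite[Sect.~1]{BM} ask whether there are similar rules for the other fields, and whether a non-simple singularity has a $\mathcal W$-algebra larger than the Virasoro algebra. In genus zero there are indeed infinitely many further constraints \cite{LYZZ}. We prove that for the full partition function, under a condition on the monodromy, there are none.

Let $M$ be a semisimple Frobenius manifold with diagonalizable operator $\mu$ and with a fixed system of deformed flat coordinates. Let $Z$ be its partition function \cite{Gi1,DZ2}. Fix a point $t_*\in M$ with pairwise distinct canonical coordinates $u_1,\dots,u_n$, and an integer $K_0>2+\max|\mu_\al|$, where $\mu_\al$ are the eigenvalues of $\mu$. Put
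$$
B_K=\{T:\ T^{\al,p}=0\ \mbox{for}\ p>K\},
$$
and let $\OO_K$ be the ring of germs of holomorphic functions on $B_K$ at $T_*=(t_*,0,0,\dots)$. For a finite unordered list $I$ of indices $(\al,p)$ let $\pal_I$ be the corresponding derivative, and put $\F_I=\pal_I\F$. Indices with $p>K$ are allowed: we always differentiate first and restrict to $B_K$ afterwards. The {\it weight} of a monomial $\F_{I_1}\cdots\F_{I_k}$ is $|I_1|+\dots+|I_k|$.

\medskip
\noindent{\bf Definition 1.1.} An {\it identity} for $Z$ is a sequence $\Phi=(\Phi_K)_{K\ge1}$, where $\Phi_K$ is a polynomial in symbols $\F_I$, $I\ne\emptyset$, with coefficients in $\OO_K[\epsilon]$, such that
\begin{itemize}
\item[(i)] $\Phi_{K+1}$ restricts to $\Phi_K$ on $B_K$;
\item[(ii)] the weights of all monomials are bounded by a number $N$ independent of $K$;
\item[(iii)] $\Phi_K$ vanishes on $B_K$ when the derivatives of $\log Z$ are substituted.
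\end{itemize}
It is {\it linear} if each $\Phi_K$ is a linear combination of $1$ and the ratios $\pal_IZ/Z$.

\medskip
The sequence is only a device for allowing infinite sums like $\sum_pT^{\al,p+1}\pal_{\al,p}$. Every Virasoro constraint, $\mathcal W$-constraint or single Hirota equation has this form, and so does every equation of the KdV hierarchy.

\medskip
\noindent{\bf Definition 1.2.} An identity {\it follows from the Virasoro constraints} if, for every $K\ge K_0$, the product of $\Phi_K$ with some power of $\epsilon\,T^{1,K}$ lies in the ideal generated by the polynomials $\epsilon^2Z^{-1}\pal_IL_mZ|_{B_K}$.

\medskip
Such an identity holds for every solution of (\ref{vir}).

Let $S$ be the Stokes matrix of $M$. Let $\hh$ be the space with basis $\beta_1,\dots,\beta_n$ and symmetric form $(\beta_i|\beta_j)=S_{ij}+S_{ji}$. The {\it monodromy group} $W\subset GL(\hh)$ is generated by the reflections $x\mapsto x-(x|\beta_i)\beta_i$. We write $\overline W$ for the group it induces on the quotient of $\hh$ by the kernel of the form. We call $S$ {\it connected} if the graph joining $i$ and $j$ whenever $(\beta_i|\beta_j)\ne0$ is connected. These notions are unaffected by the braid group action, and by the choice of convention between $S$ and $S^{-1}$.

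\medskip
\noindent{\bf Main Theorem}\quad{\it Let $M$ be a semisimple Frobenius manifold with connected Stokes matrix.

1. If $\overline W$ is infinite, then every identity for $Z$ follows from the Virasoro constraints.

2. If $W$ is infinite, or if $n=1$, then every linear identity for $Z$ follows from the Virasoro constraints.}

\begin{cor}\label{QH}
Let $X$ be a smooth connected projective variety with $H^{\rm odd}(X)=0$ whose big quantum cohomology converges near the large radius limit and is generically semisimple. Then every linear identity for its Gromov--Witten partition function follows from the Virasoro constraints. If $\dim X\ge2$, the same is true of every identity.
\end{cor}

This covers projective spaces, Grassmannians, toric varieties \cite{Ir} and, by \cite{LLYZ}, all flag varieties. For instance, ${\bf CP}^2$ has no $\mathcal W$-constraints of finite order, local or not, beyond the consequences of (\ref{vir}).

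Some hypothesis on the monodromy is needed, as the KdV equation and the ADE models show. Polynomiality in $\epsilon$ is needed too, since otherwise one could simply equate $\F_I$ to its value. Thus the theorem does not concern relations in a fixed genus, nor equations that are infinite series in $\epsilon$, as the hierarchies of \cite{DZ2} are in general.

The proof goes as follows. For large couplings $Z$ is close to a product of tau-functions of the first Painlev\'e hierarchy. These are as transcendental as possible, so an identity for $Z$ survives when they are replaced by other solutions. It follows that the leading term of the identity vanishes on certain multi-soliton functions. Analytic continuation then produces a soliton for every root of $W$, and when $W$ is large there are enough solitons to leave room only for the Virasoro constraints.

Several ingredients are borrowed. Dressing KdV exponentials to periods, with their phase factors, is the method of Givental and Milanov \cite{Gi2,BM,Mi}, who use it to construct equations. The solitons play the part of the instantons of matrix models \cite{Da}, although no resummation is used here. Testing transcendence on the linearized equation is familiar from differential Galois theory, cf.\ \cite{CW}.

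Sect.~2 recalls Givental's formula and puts the Virasoro constraints in a normal form. Sect.~3 treats the Witten--Kontsevich tau-function, and Sect.~4 carries out the analytic continuation. The Main Theorem and Corollary \ref{QH} are proved in Sect.~5.

\section{A normal form for the Virasoro constraints}

We use the notation of \cite{DZ1}. The flat coordinates identify the tangent spaces of $M$ with one space $V$. It has a bilinear form $\langle\ ,\ \rangle$ and a basis $e_\al$ of eigenvectors of $\mu$, with $e_1$ the unity. Let $U$ be the operator of multiplication by the Euler field. Put $\HH=V[z]$ and write the couplings as
$$
q=\sum T^{\al,p}e_\al z^p-e_1z\in\HH .
$$
For $x\in\Sym\HH$ we denote by $\pal_x$ the corresponding differential operator with constant coefficients. The polynomial part of a Laurent series is denoted by $[\ ]_+$.

The gradients of the deformed flat coordinates give the matrix $\Theta=\Theta(t;1/z)=1+O(1/z)$, which satisfies
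\begin{equation}\label{theta}
(z\pal_z+\tfrac12+\mu+U/z)\circ\Theta=\Theta\circ l_0,\qquad
l_0=z\pal_z+\tfrac12+\mu+\sum_{k\ge1}R_kz^{-k}.
\end{equation}
The Virasoro operators are the quantizations of $l_m=z^{-1}(zl_0)^{m+1}$ \cite{DZ1,Gi1}. Namely, let $\pi_p$ be the momenta conjugate to $q$, and let $f=q+\sum\pi_p(-z)^{-p-1}$. Then
\begin{equation}\label{quant}
L_m=\epsilon^{-2}h_m(q,\epsilon^2\pal_q)+{\rm const}\,\delta_{m,0},\qquad
\pal h_m/\pal\pi=[l_mf]_+ ,
\end{equation}
where $h_m(q,\pi)$ is a quadratic form. We have $[L_i,L_j]=(i-j)L_{i+j}$ for $i,j\ge-1$. The second order terms $\pal_{\al,p}\pal_{\beta,p'}$ of $L_m$ have $p+p'\le m-1$. The first order terms $q^{\al,p}\pal_{\beta,p'}$ have $p'\le p+m$, and those with $p'=p+m$ are
\begin{equation}\label{top}
\prod_{j=0}^m\left(p+j+\tfrac12+\mu_\al\right)\,q^{\al,p}\,\pal_{\al,p+m}.
\end{equation}

Next we recall Givental's formula \cite[5.3, 6.8, 7.1, 7.3]{Gi1}. In the orthonormal frame of normalized idempotents $U={\rm diag}(u_1,\dots,u_n)$ and $\mu^T=-\mu$. There is a unique formal series $\rho(z)=1+O(z)$, the inverse of Givental's $R$, such that
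\begin{equation}\label{rho}
(z\pal_z+U/z)\circ\rho=\rho\circ(z\pal_z+\mu+U/z).
\end{equation}
It satisfies $\rho(z)\rho(-z)^T=1$. For a function $\theta$ of $s=(s^i_l)$, $1\le i\le n$, $l\ge0$, put
\begin{equation}\label{Xi}
(\Xi\theta)(s)=\frac{(e^\Delta\theta)(\rho s)}{(e^\Delta\theta)(0)},\qquad
\Delta=\frac12\sum\VV^{ij}_{ab}\frac{\pal^2}{\pal s^i_a\pal s^j_b},
\end{equation}
where
$$
\VV(w,z)=\sum\VV_{ab}w^az^b=\frac{1-\rho(w)\rho(z)^T}{w+z}.
$$
Let $\tau(y)$ be the Witten--Kontsevich tau-function in the shifted times $y_l=T^{1,l}-\delta_{l,1}$. If $y_0=0$, then $\tau(y+\epsilon s)/\tau(y)=1+O(\epsilon)$, and the coefficient of each power of $\epsilon$ is a polynomial in $1/y_1$ and finitely many $y_l$, $s_l$.

For each $q\in B_K$ near $T_*$ there is a unique $t$ near $t_*$ such that
$$
Q=[\Theta q]_+=Q_1z+\dots+Q_Kz^K
$$
has no constant term. The functions $t,Q_1,\dots,Q_K$ are local coordinates on $B_K$, and $Q=-e_1z$ at $T_*$. Let $\Omega(q)=\sum\Omega_{\al,p;\beta,p'}(t)q^{\al,p}q^{\beta,p'}$ be the quadratic form of the genus zero two-point functions. Givental's formula says that, with $t$ held fixed,
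\begin{equation}\label{change}
\frac{Z(q+\epsilon\sigma)}{Z(q)}=\exp\left(\frac{\Omega(q+\epsilon\sigma)-\Omega(q)}{2\epsilon^2}\right)\ZZ(s),\qquad s=[\Theta\sigma]_+,
\end{equation}
where
\begin{equation}\label{giv}
\ZZ=\Xi\,\prod_{i=1}^n\frac{\tau(y^i+\epsilon s^i)}{\tau(y^i)},\qquad y=\rho\,Q .
\end{equation}
In particular $\ZZ=1+O(\epsilon)$, and for fixed $t$ the Taylor coefficients of $\ZZ$ lie in $\C(Q)[[\epsilon]]$.

We also read (\ref{change}) as a change of the unknown function. For a vector space $H$ let $\JJ(H)$ be the ring of polynomials in the derivatives $\ZZ[x]=\pal_x\ZZ(0)$, $x\in\Sym H$, of an unknown series $\ZZ$ on $H$ with $\ZZ(0)=1$. It is graded by the weight, that is, by the total number of differentiations. The derivatives of $\log\ZZ$ form another system of homogeneous free generators. An identity of weight $\le N$, multiplied by $\epsilon^{2N}$, becomes a compatible sequence of elements of $\OO_K[\epsilon]\otimes\JJ(\HH)$ of weight $\le N$. A linear identity becomes a linear combination of the $\ZZ[x]$.

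\begin{lemma}\label{conj}
The change (\ref{change}) transforms $\epsilon L_m$ into
$$
\tilde L_m=\pal_{\ell_m}+\epsilon D_m,\qquad \ell_m=\Lambda^{m+1}(Q/z),\qquad
\Lambda=z^2\pal_z+z(\mu+\tfrac32)+U,
$$
where $D_m$ is a second order operator in $s$ independent of $\epsilon$. The vectors $\ell_m\in\HH$, $m\ge-1$, are linearly independent whenever $Q\ne0$. If $K\ge K_0$ and $Q_K\ne0$, then $\deg\ell_m=K+m$.
\end{lemma}

\pf The point of the graph of $\frac12d\Omega$ over $q$ is $f=\Theta^{-1}Q$. Expanding (\ref{quant}) at $f$, we see that $\epsilon L_m$ becomes
$$
\epsilon^{-1}a+b(\sigma)+\pal_{[l_mf]_+}+\epsilon D_m,
$$
where $a$ is constant, $b$ is linear and the derivative is taken in $\sigma$. This operator kills the series (\ref{giv}), which is $1+O(\epsilon)$. Hence $a=b=0$. In the variable $s$ the direction of the derivative is $[\Theta l_mf]_+$, which equals $\ell_m$ by (\ref{theta}).

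By (\ref{rho}), $\rho\Lambda\rho^{-1}=z^2\pal_z+\frac32z+U$. The substitution $z^l\mapsto x^l/\Gamma(l+\frac32)$ turns this operator into multiplication by $U+x$ on $V[[x]]$. So every nonzero polynomial in $\Lambda$ is injective. The last claim holds because $l+\frac32+\mu$ is invertible for $l\ge K_0-1$. \ep

Let $\LL_Q\subset\HH$ be the span of the $\ell_m$, and put
$$
\mathfrak n_Q=\ker\bigl(\JJ(\HH)\to\JJ(\HH/\LL_Q)\bigr).
$$
This ideal is generated by the elements $\ZZ[\ell_mx]$. They are the values at $\epsilon=0$ of the elements $(\pal_x\tilde L_m\ZZ)(0)$. The latter generate the {\it Virasoro ideal} $\mathfrak V_K\subset\OO_K[\epsilon]\otimes\JJ(\HH)$. Once $\epsilon$ is inverted, this is the ideal of Definition 1.2.

Call a list $I$ {\it basic} if it contains no index $(1,p)$ with $p\ge K-1$.

\begin{lemma}\label{elim}
Let $K\ge K_0$ and invert $T^{1,K}$. Then $\OO_K[\epsilon]\otimes\JJ(\HH)$ is the direct sum of $\mathfrak V_K$ and the ring of polynomials in the derivatives $\pal_I\ZZ(0)$, taken in $\sigma$, with $I$ basic.
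\end{lemma}

\pf Consider the free module spanned by the functionals $\pal_I|_{\sigma=0}$. The $\tilde L_m$ act on it from the right. Give $\pal_{1,p}$ the degree $2p+2$, and $\pal_{\al,p}$ the degree $2p+1$ for $\al\ne1$. The operator $D_m$ consists of multiplications, terms $\sigma^{\al,p}\pal_{\beta,p'}$ with $p'\le p+m$, and terms $\pal_{\al,p}\pal_{\beta,p'}$ with $p+p'\le m-1$. So it raises the degree by at most $2m+2$. By (\ref{top}),
$$
\pal_I\tilde L_m=c\,T^{1,K}\,\pal_I\pal_{1,K+m}+\mbox{terms of lower degree},\qquad c\in\C^* .
$$
Hence the functionals $\pal_I\tilde L_{m_1}\cdots\tilde L_{m_k}$ with $I$ basic and $m_1\le\dots\le m_k$ form a basis of the module. Since $[\tilde L_i,\tilde L_j]=\epsilon(i-j)\tilde L_{i+j}$, those with $k\ge1$ span the same submodule as all the $\pal_x\tilde L_m$. Thus $\mathfrak V_K$ is generated by a part of a system of free generators of the ring, and the remaining generators are the basic derivatives. \ep

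\section{From the Witten--Kontsevich tau-function to solitons}

In this section $K\ge2$ and $g=K-1$. We write $\pal_l=\pal/\pal s_l$, and a prime denotes $\pal_0$.

We need some standard facts about the KdV hierarchy \cite{Di}. If $e^{w(s)}$ is a tau-function and $v=w''$, then $\pal_a\pal_bw=\omega_{ab}[v]$, where the $\omega_{ab}$ are universal differential polynomials. So all derivatives of $w$ at $0$ are given by universal elements of the ring
$$
\mathcal B=\mathbb Q[w_0,w_1,\dots,v_0,v_1,\dots],\qquad w_l=\pal_lw(0),\quad v_j=v^{(j)}(0).
$$
The resolvent $r=1+\sum_{l\ge0}(2l+1)!!\,\omega_{0l}\,x^{-l-1}$ satisfies
\begin{equation}\label{res}
\tfrac14r'''+(2v-x)r'+v'r=0,\qquad (x-2v)r^2-\tfrac12rr''+\tfrac14r'^2=x .
\end{equation}
It is the only series $1+O(1/x)$ satisfying the second equation. Its coefficient of $x^{-l-1}$ is $4^{-l}v^{(2l)}$ plus a polynomial in lower derivatives.

The series $\tau(y+\epsilon s)$ is a tau-function \cite{Ko}. So are the solitons
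\begin{equation}\label{sol}
\exp\Bigl(\sum_{j=1}^ga_j\xi^0_{\kappa_j}\Bigr)
\sum_{J\subset\{1,\dots,g\}}\ \prod_{j\in J}c_je^{\xi^0_{\kappa_j}}
\prod_{\substack{j,k\in J\\ j<k}}\Bigl(\frac{\kappa_j-\kappa_k}{\kappa_j+\kappa_k}\Bigr)^2,
\qquad \xi^0_\kappa(s)=\sum_l\frac{2\kappa^{2l+1}s_l}{(2l+1)!!}.
\end{equation}

\begin{lemma}\label{trans}
Let $C$ be a field of characteristic zero and let $y=(0,y_1,\dots,y_K,0,\dots)$ with indeterminates $y_l$. The jets $v_0,\dots,v_{2g-1}\in C(y)[[\epsilon]]$ of $\tau(y+\epsilon s)$ are algebraically independent over the subfield $C((\epsilon))(y)$ of $C(y)((\epsilon))$.
\end{lemma}

\pf Let $y_0$ vary too, and put $D=\epsilon\,\pal/\pal y_0$ and $v=D^2\log\tau$. The string equation gives an equation of the first Painlev\'e hierarchy, of order $2g$:
\begin{equation}\label{PI}
y_0+\sum_{l=1}^Ky_l\,\omega_{0,l-1}[v]=0,
\end{equation}
with $D$ as the derivation. The value $\hat v$ of $v$ at $\epsilon=0$ is a root of $\sum y_l\hat v^l/l!$. Put $\hat y_l=\sum_ky_{l+k}\hat v^k/k!$. By \cite{IZ}, the series $v-\hat v$ and $D^jv$, $j\ge1$, lie in $\mathbb Q[\hat y_1^{-1},\hat y_2,\dots,\hat y_K][[\epsilon]]$. At $y_0=0$ we have $\hat v=0$ and $\hat y=y$. So it suffices to prove that $v,\dots,D^{2g-1}v$ are algebraically independent over
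$$
\mathbb B=C((\epsilon))(\hat v,y_1,\dots,y_K)\subset\mathbb E((\epsilon)),\qquad \mathbb E=C(\hat v,y_1,\dots,y_K).
$$

They generate a $D$-stable field $\mathbb K$ of some transcendence degree $k\le2g$ over $\mathbb B$. The derivation $D$ acts on the $k$-dimensional space of K\"ahler differentials of $\mathbb K/\mathbb B$, and this space is spanned by the $D^jdv$. The monic operator of least order killing $dv$ therefore has order $k$. It is a right factor, in $\mathbb E((\epsilon))[D]$, of the linearization $\mathcal N$ of (\ref{PI}).

The quotient of $\mathbb E[[\epsilon]][D]$ by $\epsilon$ is the commutative domain $\mathbb E[D]$. Rescale the two factors of $\mathcal N$ by powers of $\epsilon$ so that they are regular and nonzero at $\epsilon=0$. As in Gauss's lemma, their product is still $\mathcal N$. Since $\mathcal N$ mod $\epsilon$ has degree $2g$, it has a factor of degree $k$. But $\mathcal N$ mod $\epsilon$ equals $y_1$ plus a polynomial in $D,\hat v,y_2,\dots,y_K$, so it is irreducible. Hence $k=0$ or $k=2g$.

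If $k=0$, then $v$ satisfies a nonzero polynomial equation over $C((\epsilon))[\hat v,\hat y]$. Divide it by the largest possible power of $\hat y_K=y_K$ and set $y_K=0$. Repeat until $K=2$. This produces a solution of the first Painlev\'e equation
$$
y_0+y_1v+y_2\bigl(\tfrac12v^2+\tfrac1{12}D^2v\bigr)=0
$$
that is algebraic in $y_0$. Only finitely many constants are involved, so they can be embedded in $\C$. But this equation has no algebraic solutions \cite{GLS}. \ep

We now take $n$ copies of $\tau$ and perturb the times. Let $\bar y^i_l$, $1\le l\le K$, and $a^i_j,c^i_j$, $1\le j\le g$, be indeterminates. Let $\kk$ be the algebraic closure of $\C(\bar y,a,c)$. Suppose that $y^i_l\in\C[\bar y,\delta]$ satisfy
\begin{equation}\label{times}
y^i_0=0,\qquad y^i_l=\bar y^i_l\quad(1\le l\le K),\qquad y^i_l=O(\delta^{l-K})\quad(l>K).
\end{equation}
Put
$$
Y^i(x)=\sum_{l\ge1}Y^i_lx^{l-1},\qquad Y^i_l=\frac{y^i_l}{(2l-1)!!}.
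$$
Modulo $\delta$ this is a generic polynomial of degree $g$. So it has $g$ roots $(\kappa^i_j)^2$ with $\kappa^i_j\in\kk[[\delta]]$.

\begin{prop}\label{local}
Let $\Psi\in(\kk[\epsilon]\otimes\mathcal B^{\otimes n})[[\delta]]$ vanish on the jets of the $n$ tau-functions $\tau(y^i+\epsilon s^i)$. Then $\Psi|_{\epsilon=0}$ vanishes on the jets of the $n$ solitons (\ref{sol}) with parameters $\kappa^i_j,a^i_j,c^i_j$.
\end{prop}

\pf It suffices to work over $\kk_e=\kk[\delta]/\delta^e$ for each $e$. All sums are then finite.

{\it Step 1: the relations.} We consider one factor and drop the index $i$. In the variables $s$ the Virasoro constraints for $\tau$ read $G_m=0$, where
\begin{align*}
G_m={}&\sum_l\frac{(2l+2m+1)!!}{(2l-1)!!}\,(y_l+\epsilon s_l)\,\pal_{l+m}w
+\epsilon\Bigl(\frac{s_0^2}2\,\delta_{m,-1}+\frac{\delta_{m,0}}8\Bigr)\\
&+\frac\epsilon2\sum_{a+b=m-1}(2a+1)!!\,(2b+1)!!\,(\pal_a\pal_bw+\pal_aw\,\pal_bw).
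\end{align*}
Let $H_m$ be the coefficient of $x^{-m-2}$ in $Yr$. The following elements of $\kk_e[\epsilon]\otimes\mathcal B$ vanish on the jet of $\tau$:
\begin{itemize}
\item[(a)] $\pal_0^{j+1}G_{-1}(0)=H_{-1}^{(j)}+\epsilon\,\delta_{j,1}$, for $j\ge0$;
\item[(b)] $G_m(0)$, for $m\ge-1$;
\item[(c)] $\pal_0G_m(0)=H_m+\epsilon\,\bigl((2m+1)!!\,w_m+\cdots\bigr)$, for $0\le m<g$.
\end{itemize}
The dots stand for a polynomial in $w_0,\dots,w_{m-1}$ and the $v_j$.

Modulo $\delta$, the elements (a) and (b) are triangular, with invertible leading coefficients, in $v_{2g+j}$ and $w_{K+m}$ respectively. As $\delta$ is nilpotent, the quotient by (a) and (b) is the polynomial ring over $\kk_e[\epsilon]$ in
\begin{equation}\label{free}
v_0,\dots,v_{2g-1},\ w_0,\dots,w_{g-1}.
\end{equation}
In this ring every $v_j$ is a polynomial in $v_0,\dots,v_{2g-1}$. After inverting $\epsilon$, the equations (c) eliminate $w_0,\dots,w_{g-1}$ as well.

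So, modulo (a), (b), (c) for all $n$ factors, some $\epsilon^k\Psi$ is congruent to a polynomial in the $v^i_j$, $j<2g$. This polynomial vanishes on the jets of the tau-functions. Applying Lemma \ref{trans} to each factor, with the variables of the other factors included in $C$, we see that these $2gn$ jets are algebraically independent over $\kk(\epsilon)$ modulo $\delta$. Inspecting the lowest power of $\delta$ shows that the polynomial is zero. Hence $\Psi$ vanishes at every solution of (a), (b), (c) with values in $\kk_e[[\epsilon]]$.

At $\epsilon=0$ the expression $G_m$ is the derivative of $w$ along a constant vector, on which $\xi^0_\kappa$ takes the value $2\kappa^{2m+3}Y(\kappa^2)$. So the soliton satisfies all the equations $G_m=0$ at $\epsilon=0$. It remains to lift its jet to a solution of (a), (b), (c) over $\kk_e[[\epsilon]]$. By Hensel's lemma it suffices to show that at $\delta=\epsilon=0$ the differentials of $H_0,\dots,H_{g-1}$ in the variables (\ref{free}) are independent at the soliton.

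{\it Step 2: the differentials.} Put $\delta=\epsilon=0$ and impose (a). We use the usual coordinates of finite-gap theory \cite{Mu}. Write
$$
Yr=b+H,\qquad H=\sum_{m\ge0}H_mx^{-m-2},
$$
where $b$ is a polynomial in $x$ of degree $g$ with leading coefficient $Y_K$. The other coefficients of $b$, together with those of $b'$, are triangular coordinates on the space of $(v_0,\dots,v_{2g-1})$.

The linear operator in (\ref{res}) kills $Yr$. So it sends $b$ to a polynomial that is $O(1/x)$, that is, to zero. It follows that the polynomial
$$
P=(x-2v)b^2-\tfrac12bb''+\tfrac14b'^2
$$
satisfies $P'=0$. By the uniqueness in (\ref{res}), $r=b\sqrt{x/P}$. Therefore $P=x(Y-H/r)^2$. At the soliton $H=0$, so there
$$
P=xY^2,\qquad dP=-2xY\,dH/r .
$$

For the soliton, $b$ has $g$ simple roots and none of them is a root of $xY$. Indeed, at $c=0$ we have $b=Y$, whose roots are simple and nonzero. Moreover
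$$
r=1+\sum_j\frac{4c_j\kappa_j^2}{x-\kappa_j^2}+O(c^2),
$$
so $b(\kappa_j^2)$ has a nonzero term linear in $c_j$.

Consider the $g$-dimensional space of tangent vectors with $db=0$. Suppose that $dH_0,\dots,dH_{g-1}$ vanish on such a vector. Then the polynomial $dP$ is $O(1/x)$, hence zero. At a root of $b$ we have $dP=\frac12b'\,d(b')$ and $b'^2=4xY^2\ne0$. So $d(b')$, a polynomial of degree less than $g$, has $g$ roots. Thus the vector is zero, and the $g$ differentials are independent. \ep

\section{From solitons to periods}

In this section $t$ is fixed. Put $\C^\circ=\C\setminus\{u_1,\dots,u_n\}$ and choose a disc $\mathbb D\subset\C^\circ$. A {\it period} is a sequence of $V$-valued holomorphic functions $J_l(\la)$, $l\in\mathbb Z$, on $\mathbb D$ such that
\begin{equation}\label{per}
\pal_\la J_l=J_{l-1},\qquad(\la-U)J_{l-1}=(l+\tfrac12-\mu)J_l .
\end{equation}
For $l\ge K_0-1$ the component $J_l$ is an arbitrary solution of a Fuchsian system of rank $n$. The other components are obtained from it by multiplying by rational matrices. So the periods form an $n$-dimensional space, and they continue analytically along all paths in $\C^\circ$.

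A period defines linear forms $\xi_\la$ on $\HH$ by $\xi_\la(z^la)=\langle J_l(\la),a\rangle$, and (\ref{per}) gives
\begin{equation}\label{eigen}
\xi_\la(\Lambda s)=\la\,\xi_\la(s).
\end{equation}
By (\ref{rho}), the formula
\begin{equation}\label{van}
\xi_\la(s)=\xi^0_\kappa\bigl((\rho s)^i\bigr),\qquad\la=u_i+\kappa^2/2,
\end{equation}
defines a formal period at $u_i$. It converges because the singularity is regular.

We use the following known facts (\cite{BJL}, \cite[Lecture 5]{Du}, \cite{CM}). The expression $\langle J_{-1},(\la-U)\tilde J_{-1}\rangle$ does not depend on $\la$, and it defines a symmetric form on the periods. The $n$ periods (\ref{van}), continued to $\mathbb D$ along a distinguished system of paths, form a basis with Gram matrix $S+S^T$. The monodromy around $u_i$ is the reflection in the $i$-th of them.

We therefore identify the space of periods with $\hh$, and write $J^\al_l$ and $\xi^\al_\la$ for $\al\in\hh$. The elements of the orbits $W\beta_i$ are called {\it roots}. If $S$ is connected, each of these orbits spans $\hh$, because an invariant subspace containing $\beta_i$ also contains its neighbours in the graph.

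Given $Q$, define $\phi_\la\in\hh^*$ by $\phi_\la(\al)=\xi^\al_\la(Q/z)$. Then
\begin{equation}\label{node}
\xi^\al_\la(\ell_m)=\la^{m+1}\phi_\la(\al).
\end{equation}
If $\la_1,\dots,\la_\nu$ are distinct and $\nu\le K-K_0$, then
\begin{equation}\label{onto}
Q\longmapsto(\phi_{\la_1},\dots,\phi_{\la_\nu})\in(\hh^*)^\nu\quad\mbox{is surjective, already on the subspace }Q_K=0.
\end{equation}
To see this, take $Q=z\,p(\Lambda)z^{K_0-1}a$ with $\deg p<\nu$, and use (\ref{eigen}) and interpolation.

Two periods (\ref{van}), at $u_i$ and $u_j$, have a {\it phase factor} $A(\la_1,\la_2)$ defined by
\begin{equation}\label{phase}
\log A=2\delta_{ij}\log\frac{\kappa_1-\kappa_2}{\kappa_1+\kappa_2}
+\sum_{a,b}\VV^{ij}_{ab}\,\xi^0_{\kappa_1}(z^a)\,\xi^0_{\kappa_2}(z^b).
\end{equation}
The next formula is a version of the phase form of \cite{Gi2,Mi}.

\begin{lemma}\label{form}
The series in (\ref{phase}) converges, and
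$$
d\log A=\frac{\bigl\langle J_{-1}(\la_1),\,\bigl((\la_2-U)\,d\la_1-(\la_1-U)\,d\la_2\bigr)\tilde J_{-1}(\la_2)\bigr\rangle}{\la_1-\la_2},
$$
where $J,\tilde J$ are the two periods. So $A$ continues along every path in $\C^\circ\times\C^\circ$ that avoids the diagonal. If the path ends in $\mathbb D^2$ with the roots $\al_1,\al_2$, then $A$ equals $(\la_1-\la_2)^{(\al_1|\al_2)}$ times an invertible holomorphic function.
\end{lemma}

\pf Put $\xi^0_\kappa(z^{-1})=2/\kappa$. Under $\xi^0_\kappa$ the operators $\pal_\la$ and $\la\pal_\la$ correspond to $1/z$ and $z\pal_z+\frac12+u_i/z$. The definition of $\VV$, equation (\ref{rho}) and $\mu^T=-\mu$ give
$$
\Bigl(\frac1w+\frac1z\Bigr)\VV=\frac{1-\rho(w)\rho(z)^T}{wz},\qquad
(w\pal_w+z\pal_z+1)\VV+\frac{U\VV}w+\frac{\VV U}z=\frac{U-\rho(w)U\rho(z)^T}{wz}.
$$
The terms $1/wz$ and $U/wz$ contribute $4\delta_{ij}/\kappa_1\kappa_2$ and $4u_i\delta_{ij}/\kappa_1\kappa_2$. These cancel against the derivatives of the logarithm in (\ref{phase}). Thus
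$$
(\pal_{\la_1}+\pal_{\la_2})\log A=-\langle J_{-1},\tilde J_{-1}\rangle,\qquad
(\la_1\pal_{\la_1}+\la_2\pal_{\la_2})\log A=-\langle J_{-1},U\tilde J_{-1}\rangle,
$$
which is the stated formula. It shows that the $\kappa_1$-derivative of the series in (\ref{phase}) converges after multiplication by $\la_1-\la_2$. Hence this derivative converges. So does the series, which vanishes at $\kappa_1=0$. Finally, the residue of $d\log A$ on the diagonal is $(\al_1|\al_2)$. \ep

\noindent{\bf Definition 4.1.} A {\it relation} at level $K$ is an element $\Phi\in\C[Q_1,\dots,Q_K,\epsilon]\otimes\JJ(\HH)$ that vanishes on the series (\ref{giv}). Its {\it leading term} is $\Phi^0=\Phi|_{\epsilon=0}$.

\medskip
We test leading terms on the functions
\begin{equation}\label{test}
\ZZ=\exp\sum_{j=1}^\nu a_j\xi_j,\qquad\quad
\ZZ={\rm const}\sum_{J\subset\{1,\dots,\nu\}}\ \prod_{j\in J}c_je^{\xi_j}\prod_{\substack{j,k\in J\\ j<k}}A_{jk}.
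\end{equation}
The second one is normalized by $\ZZ(0)=1$ and expanded in powers of the $c_j$.

\begin{prop}\label{global}
Let $\Phi$ be a relation at level $K\ge K_0$, let $\nu\le K-K_0$, and let $\al_1,\dots,\al_\nu$ be roots. Suppose that $\la_1,\dots,\la_\nu\in\mathbb D$ are distinct and that $Q$ satisfies
\begin{equation}\label{inc}
\phi_{\la_j}(\al_j)=0,\qquad j=1,\dots,\nu .
\end{equation}
Then $\Phi^0(Q)$ vanishes on the functions (\ref{test}). Here $\xi_j=\xi^{\al_j}_{\la_j}$, and the $A_{jk}$ are branches of the phase factors for $\al_j,\al_k$, locally holomorphic in $\la$ and independent of $Q$.
\end{prop}

\pf {\it Step 1: near the canonical coordinates.} Choose $Q=Q(\bar y,\delta)$ so that
$$
(\rho Q)^i_l=\delta^{-2l-1}\bar y^i_l,\qquad1\le l\le K.
$$
This is an invertible linear substitution, and every coefficient of $\rho Q$ is $O(\delta^{-2K-1})$. By the $L_0$ constraint, $\tau$ changes only by a constant factor when its $l$-th argument is multiplied by $\delta^{2l+1}$ for all $l$. Rescale $y$ and $s$ in this way. The new times satisfy (\ref{times}).

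In (\ref{Xi}) each derivative with respect to $s_l$ now carries the factor $\delta^{2l+1}$. So every Taylor coefficient of $\Xi\theta$, for $\theta$ a product of $n$ KdV tau-functions, is given by a universal element of $(\C\otimes\mathcal B^{\otimes n})[[\delta]]$. Substitute these into $\Phi$ and multiply by a power of $\delta$. We get an element $\Psi$ to which Proposition \ref{local} applies. Hence $\Phi^0$ vanishes on the image under $\Xi$ of the product of the $n$ solitons.

In the original variables the wave numbers are $\delta\kappa^i_j$. The operator $e^\Delta$ multiplies the exponential of a linear form $\xi$ by $e^{\VV(\xi,\xi)/2}$, and the substitution $s\mapsto\rho s$ produces the periods (\ref{van}). Put either $c=0$ or $a=0$, and absorb the factors $e^{\VV(\xi,\xi)/2}$ of the single solitons into the $c_j$. We obtain the two functions (\ref{test}), for any subset of the $n(K-1)$ points
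$$
\la=u_i+(\delta\kappa^i_j)^2/2 .
$$
The equation $Y^i((\kappa^i_j)^2)=0$ is exactly (\ref{inc}).

So far these are identities of formal series in $\delta$. Let $\bar y$ lie in a small generic ball. By the convergence of (\ref{van}) and (\ref{phase}) and the implicit function theorem, all the series converge for small $\delta$. Fixing $\delta\ne0$, we get the vanishing for all $Q$ in a nonempty open set, with the $\la_j$ holomorphic functions of $Q$.

{\it Step 2: continuation.} Let $\al_j\in W\beta_{i_j}$. Select $\nu$ of the above points, the $j$-th one near $u_{i_j}$. This is possible since $\nu\le K-1$. The functions $\xi_j$ and $A_{jk}$ extend to the universal covering of the space of $\nu$ distinct ordered points of $\C^\circ$. By (\ref{onto}), the equations (\ref{inc}) define a vector bundle over this covering. Its total space is a connected manifold of dimension $nK$. Step 1 gives the vanishing on an open subset of it, hence everywhere. The fundamental group of the configuration space maps onto $\pi_1(\C^\circ)^\nu$, so the given roots are reached. \ep

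\begin{lemma}\label{indep}
Let $S$ be connected and $\overline W$ infinite. Then the $A_{jk}$, $j<k$, are algebraically independent over the field $\mathbb K$ generated over $\C$ by the $\la_j$ and the components of the $J_l^{\al_j}(\la_j)$.
\end{lemma}

\pf We start with the argument of Kolchin and Ostrowski. The field $\mathbb K$ is stable under differentiation, and it contains the logarithmic derivatives of the $A_{jk}$. Suppose that the Laurent monomials $A^m=\prod A_{jk}^{m_{jk}}$ are linearly dependent over $\mathbb K$. Take a shortest relation and normalize one of its terms to $1$. Its derivatives are shorter relations, so each term is constant. Thus $A^m=P_1/P_2$ for some $m\ne0$, where $P_1,P_2$ are polynomials in the generators of $\mathbb K$. Say $m_{12}\ne0$.

Continue this equality along loops in the configuration space. The roots $\al_1,\al_2$ are replaced by arbitrary elements $\al_1',\al_2'$ of their orbits. The periods depend linearly on the roots. So all continuations of $P_1$ and $P_2$ are nonzero elements of one finite-dimensional space of holomorphic functions on $\mathbb D^\nu$. Their orders of vanishing along $\la_1=\la_2$ therefore take finitely many values. By Lemma \ref{form}, so does $m_{12}(\al_1'|\al_2')$.

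Since $W\al_2$ spans $\hh$, the orbit $W\al_1$ is finite modulo the kernel of the form. Since it spans $\hh$ too, $\overline W$ is finite. This is a contradiction. \ep

\section{From the monodromy group to completeness}

From now on $S$ is connected. Let $\mathcal C\subset\hh$ be the Zariski closure of the union of the lines through the roots.

\begin{lemma}\label{cone}
If $W$ is infinite, then $\mathcal C\cap\ker\phi$ spans $\ker\phi$ for generic $\phi\in\hh^*$.
\end{lemma}

\pf Let $G$ be the identity component of the Zariski closure of $W$. Then $\mathcal C$ is the union of finitely many irreducible cones $\overline{\C\,G\beta}$, with $\beta$ a root. Let $\hh_\beta$ be the span of $G\beta$. The orbit $W\beta$ spans $\hh$, so it is infinite, and so is $G\beta$. A line contains at most two vectors of square $2$. Hence each cone has dimension at least two.

A general hyperplane section of an irreducible nondegenerate projective variety of positive dimension spans the hyperplane \cite[Prop.~18.10]{Ha}. So a linear form $\psi$ vanishing on $\mathcal C\cap\ker\phi$ coincides on each $\hh_\beta$ with a multiple $c_\beta\phi$.

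Let $\al,\beta$ be roots with $(\al|\beta)\ne0$. Choose $\gamma\in G$ such that $\gamma\beta$ is not proportional to $\beta$. Write $r_\beta$ for the reflection in $\beta$. The element $r_{\gamma\beta}r_\beta=\gamma\,r_\beta\gamma^{-1}r_\beta$ lies in $G$. Hence
$$
r_{\gamma\beta}r_\beta\,\al-\al=-(\al|\beta)\,\beta-(r_\beta\al|\gamma\beta)\,\gamma\beta
$$
is a nonzero vector of $\hh_\al\cap\hh_\beta$. As $\phi$ is generic, $c_\al=c_\beta$. By connectedness all the $c_{\beta_i}$ are equal, so $\psi$ is a multiple of $\phi$. \ep

\begin{lemma}\label{tensor}
Let $W$ be infinite and $\nu\le K-K_0$. Let $\Gamma(Q)\in\HH^{\otimes\nu}$ depend polynomially on $Q$. Suppose that
\begin{equation}\label{zero}
\bigl(\xi^{\al_1}_{\la_1}\otimes\dots\otimes\xi^{\al_\nu}_{\la_\nu}\bigr)\,\Gamma(Q)=0
\end{equation}
whenever the $\al_j$ are roots, the $\la_j\in\mathbb D$ are distinct and (\ref{inc}) holds. Then $\Gamma(Q)$ maps to zero in $(\HH/\LL_Q)^{\otimes\nu}$ whenever $Q_K\ne0$.
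\end{lemma}

\pf Fix the $\la_j$. By (\ref{onto}), the equations (\ref{inc}) define an algebraic vector bundle over $(\hh\setminus0)^\nu$. The set of $(\al_1,\dots,\al_\nu)$ such that (\ref{zero}) holds on the whole fibre is Zariski closed and stable under rescalings. So it contains $(\mathcal C\setminus0)^\nu$. By Lemma \ref{cone} and (\ref{onto}), for generic $Q$ the equality (\ref{zero}) holds for all $\al_j\in\ker\phi_{\la_j}$. By continuity this is true for all $Q$ and all $\la_j\in\mathbb D$ such that every $\phi_{\la_j}$ is nonzero.

Since $W$ is infinite, $n\ge2$. So for almost all $Q$ the form $\phi_\la$ is nonzero for every $\la\in\C^\circ$, and all components $Q^i_1$ are nonzero. We claim that for such $Q$ the common kernel of the forms $\xi^\al_\la$, with $\la\in\mathbb D$ and $\al\in\ker\phi_\la$, is $\LL_Q$.

It contains $\LL_Q$ by (\ref{node}). Conversely, let $s$ lie in it. Then $\xi^\al_\la(s)=c(\la)\phi_\la(\al)$ for all $\al\in\hh$, with a scalar function $c$. For large $l$, both $\xi^\al_\la(s)$ and $\phi_\la(\al)$ are pairings of $J^\al_l(\la)$ with rational vector functions, and $\al\mapsto J^\al_l(\la)$ is an isomorphism. So $c$ is rational. It has no poles in $\C^\circ$ because $\phi_\la\ne0$. It has no pole at $u_i$, because for the period (\ref{van})
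$$
\xi_\la(s)=O(\kappa),\qquad\xi_\la(Q/z)=2Q^i_1\kappa+O(\kappa^3).
$$
Thus $c$ is a polynomial, and $s-c(\Lambda)(Q/z)$ is killed by all $\xi^\al_\la$. By (\ref{van}) it is zero. This proves the claim.

Linear forms that separate the points of a space have tensor products that separate the points of its tensor powers. So the lemma holds for almost all $Q$. It extends to all $Q$ with $Q_K\ne0$ by continuity, since $\deg\ell_m=K+m$ there. \ep

\begin{prop}\label{lead}
Let $\Phi$ be a relation of weight $\le N$ at level $K\ge K_0+N$. Suppose that $\overline W$ is infinite, or that $\Phi$ is linear and either $W$ is infinite or $n=1$. Then $\Phi^0(Q)\in\mathfrak n_Q$ whenever $Q_K\ne0$.
\end{prop}

\pf The component of weight zero vanishes because $\ZZ=1+O(\epsilon)$.

Suppose first that $\Phi$ is linear. Its value on $e^\xi$ is a polynomial in $\xi\in\HH^*$, and we must show that this polynomial vanishes on the annihilator of $\LL_Q$. If $W$ is infinite, use the first function in (\ref{test}). The coefficient of $a_1\cdots a_\nu$ is the polarization of the component of weight $\nu$, so Lemma \ref{tensor} applies.

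If $n=1$, the map $s\mapsto\xi_\la(s)/\kappa$ identifies $\HH$ with $\C[\la]$. It identifies $\LL_Q$ with the ideal of the $K-1$ points found in Step 1 of the proof of Proposition \ref{global}. Their forms $\xi_j$ span the annihilator of $\LL_Q$. That step therefore gives the claim on an open set of $Q$. As the condition is algebraic, it holds whenever $Q_K\ne0$.

Now let $\overline W$ be infinite. Regard $\Phi^0$ as a polynomial function of $\log\ZZ$, and let $d^k\Phi^0$ be its $k$-th differential at $0$. Put $\xi_J=\sum_{j\in J}\xi_j$. For the second function in (\ref{test}), the Mayer expansion shows that the coefficient of $\prod_{j\in J}c_j$ in $\log\ZZ$ is
$$
\varphi_J\,(e^{\xi_J}-1),\qquad
\varphi_J=\sum_{\substack{\text{connected}\\ \text{graphs on }J}}\ \prod_{\text{edges }jk}(A_{jk}-1).
$$
So the coefficient of $c_1\cdots c_\nu$ in Proposition \ref{global} gives
$$
\sum\varphi_{J_1}\cdots\varphi_{J_k}\ d^k\Phi^0\bigl(e^{\xi_{J_1}}-1,\dots,e^{\xi_{J_k}}-1\bigr)=0,
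$$
where the sum runs over all partitions of $\{1,\dots,\nu\}$ into nonempty sets $J_1,\dots,J_k$.

The general solution $Q$ of (\ref{inc}) is linear in some free parameters, with coefficients in the field $\mathbb K$ of Lemma \ref{indep}. By that lemma the $A_{jk}$ may be treated as indeterminates. Different partitions involve different graphs, hence different monomials in the $A_{jk}-1$. Therefore each term vanishes:
$$
d^k\Phi^0\bigl(e^{\xi_{J_1}}-1,\dots,e^{\xi_{J_k}}-1\bigr)=0 .
$$
The same holds with each $J_a$ replaced by a subset, since the argument applies to fewer points. An alternating sum over these subsets gives
\begin{equation}\label{polar}
d^k\Phi^0\Bigl(\prod_{j\in J_1}(e^{\xi_j}-1),\dots,\prod_{j\in J_k}(e^{\xi_j}-1)\Bigr)=0 .
\end{equation}

We finish by descending induction on $\nu\le N$. The components of $\Phi^0$ of weight less than $\nu$ do not contribute to (\ref{polar}). Those of weight greater than $\nu$ lie in $\mathfrak n_Q$ by induction. They do not contribute either, since the $\xi_j$ annihilate $\LL_Q$. Here we may assume $Q_K\ne0$, because such $Q$ are dense among the solutions of (\ref{inc}), by (\ref{onto}). What remains is
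$$
d^k\Phi^0\Bigl(\prod_{j\in J_1}\xi_j,\dots,\prod_{j\in J_k}\xi_j\Bigr)=0 .
$$
This has the form (\ref{zero}). Applying Lemma \ref{tensor} for every partition, we conclude that the component of weight $\nu$ lies in $\mathfrak n_Q$. \ep

\noindent{\it Proof of the Main Theorem.} Let $\Phi\in\OO_K[\epsilon]\otimes\JJ(\HH)$ vanish on $\ZZ$ and have weight $\le N\le K-K_0$. In part 2 we assume that $\Phi$ is linear; linearity is preserved by every step below. We claim that
\begin{equation}\label{step}
\Phi\equiv\epsilon\,\Phi'\pmod{\mathfrak V_K},
\end{equation}
where $\Phi'$ vanishes on $\ZZ$ and has weight $\le N+1$.

Fix $t$ near $t_*$. The finitely many coefficients of $\Phi$ are holomorphic functions of $Q$, and they satisfy a system of linear equations over $\C(Q)$. So $\Phi$ is a combination, with meromorphic coefficients, of relations in the sense of Definition 4.1 that involve the same monomials. By Proposition \ref{lead}, $\Phi^0\in\mathfrak n_Q$ at a dense set of points of $B_K$ near $T_*$.

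Choose $k\ge K$ so that $\Phi$ involves only polynomials of degree $\le k$ in $\HH$. When $Q_K\ne0$, the part of $\LL_Q$ of degree $\le k$ is spanned by $\ell_{-1},\dots,\ell_{k-K}$. By Lemma \ref{conj} these vectors are independent at $T_*$. So they extend to a basis, over $\OO_K$, of the polynomials of degree $\le k$. Write $\Phi^0$ in this basis. A monomial containing no $\ell_m$ has a coefficient vanishing on a dense set, hence zero. Thus
$$
\Phi^0=\sum C_{m,x}\,\ZZ[\ell_mx],\qquad C_{m,x}\in\OO_K\otimes\JJ(\HH),
$$
with all summands of weight $\le N$. Subtracting $\sum C_{m,x}\,(\pal_x\tilde L_m\ZZ)(0)$ from $\Phi$ gives (\ref{step}).

Now take an identity of weight $\le N$, rewritten by (\ref{change}). Fix $K\ge K_0$ and $j\ge1$, and choose $K'\ge\max(K,K_0+N+j)$. Apply (\ref{step}) $j$ times on $B_{K'}$ and then restrict to $B_K$. This shows that $\Phi_K$ is divisible by $\epsilon^j$ modulo $\mathfrak V_K$. So its basic component in the decomposition of Lemma \ref{elim} is divisible by $\epsilon^j$. That component is a polynomial in $\epsilon$ which does not depend on $j$, so it is zero. Hence $\Phi_K$ lies in $\mathfrak V_K$ after $T^{1,K}$ is inverted. \ep

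The proof also gives a statement about a single space $B_K$.

\begin{cor}
Let $S$ be connected, $\overline W$ infinite and $K\ge K_0+N$. The functions $\F_I|_{B_K}$ with $I$ basic and nonempty satisfy no nonzero polynomial relation of weight $\le N$ over $\OO_K[\epsilon]$.
\end{cor}

\pf Rewrite such a relation by (\ref{change}), and normalize it so that its value at $\epsilon=0$ exists and is nonzero. It is a polynomial in the basic derivatives. By (\ref{step}) and Lemma \ref{elim} it is divisible by $\epsilon$, a contradiction. \ep

\noindent{\it Proof of Corollary \ref{QH}.} Set the Novikov variables equal to $1$. By \cite{Te,CI}, the Gromov--Witten potentials converge and are given by Givental's formula. So we only have to check the hypotheses of the Main Theorem.

Let $d=\dim X$. If $d=0$, then $n=1$. If $d=1$, then $X={\bf CP}^1$ and $S_{12}=\pm2$, so $S$ is connected and $W$ is infinite. Assume $d\ge2$.

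Let $L$ be an ample class. We may take for $M$ a connected domain in $V=H^*(X;\C)$ that is invariant under $t\mapsto t+2\pi iL$ and contains $\zeta L$ for ${\rm Re}\,\zeta\ll0$. The matrix
$$
\mathcal Y(t,z)=\Theta(t;1/z)\,z^{-\mu}z^{-c_1}
$$
is a fundamental solution of the deformed flat connection. The divisor equation gives $\mathcal Y(t+2\pi iL,z)=\mathcal Y(t,z)\,e^{2\pi iL}$. As ${\rm Re}\,\zeta\to-\infty$, the product at $\zeta L$ tends to the cup product, and $\Theta e^{-\zeta L/z}\to1$ uniformly on $|z|=1$.

We use the following facts from \cite[Lecture 4]{Du}. The solutions with standard asymptotics in a sector at $z=0$ are $\mathcal Y\beta_i$, for a basis $\beta_i$ of $V$. This identifies $\hh$ with $V$. The form $(\ |\ )$ is then independent of $t$, and its kernel is the kernel of $1+(-1)^de^{2\pi ic_1}$. When $t$ moves, the basis changes only by permutations, signs and reflections in its own elements. So the set of roots does not depend on $t$. Comparing $t$ with $t+2\pi iL$, we see that the isometry $e^{2\pi iL}$ preserves this set.

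Suppose that $\overline W$ is finite. Then $e^{2\pi iL}$ permutes a finite spanning set of the quotient of $V$ by the kernel of the form. Being unipotent, it acts trivially on this quotient. So the class $L$ lies in the kernel. For even $d$ the kernel is zero, which is absurd. For odd $d$ we get $Lc_1=0$, hence $c_1=0$ by the hard Lefschetz theorem. Then the dimension axiom makes $H^{>0}(X)$ a nilpotent ideal for every $t$. This contradicts semisimplicity.

Suppose that $S$ is not connected. The components of its graph decompose $V$ into an orthogonal direct sum. The summands are the spans of the connected components of the set of roots, so $e^{2\pi iL}$ permutes them. Some power of it preserves each summand, and therefore so does $L$. Let $\Pi$ be the projector onto one summand, of dimension $n_1$ with $0<n_1<n$. Put
$$
P(t,z)=\mathcal Y\,\Pi\,\mathcal Y^{-1}.
$$
The Stokes matrix is block diagonal, so $P$ is single-valued in $z\in\C^*$. For $t$ near $t_*$ it has a limit as $z\to0$ in both Stokes sectors, namely multiplication by a sum of $n_1$ primitive idempotents. By analytic continuation, for every $t\in M$ the function $P$ is holomorphic at $z=0$, and $P(t,0)$ is multiplication by an idempotent and has trace $n_1$.

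Since $\Pi$ commutes with $L$, the function $P(\zeta L,z)$ converges uniformly on $|z|=1$ as ${\rm Re}\,\zeta\to-\infty$. Hence it converges at $z=0$ too. The limit is cup multiplication by an idempotent, with trace $n_1$. This is impossible, because $H^*(X)$ is a local ring. \ep

\section{Concluding remarks}

\noindent1. The hypotheses of the Main Theorem are also easy to check in singularity theory.

\medskip
\noindent{\bf Example 6.1.} For an isolated hypersurface singularity in an odd number of variables, $S+S^T$ is, up to sign, the intersection matrix of the vanishing cycles. Its graph is connected. The group $W$ is finite only for the simple singularities, and the form is semidefinite only for the simple and simple elliptic ones \cite{AGV}. A finite $\overline W$ forces the form to be semidefinite, since it acts absolutely irreducibly on a real space. So for a non-simple singularity every linear identity follows from the Virasoro constraints. In this sense the $\mathcal W$-constraints of \cite{BM} have no analogue of finite order beyond the ADE case. If the singularity is not simple elliptic either, the same holds for all identities.

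\medskip
\noindent2. Derivatives with respect to $\epsilon$ give nothing new. The dilaton equation expresses $\epsilon\,\pal_\epsilon$ through derivatives in the couplings, and the substitution preserves the conditions of Definition 1.1. So, under the hypotheses of the Main Theorem, an identity containing such derivatives follows from the Virasoro constraints together with the dilaton equation.

\medskip
\noindent3. Several cases are not settled here. We have not described the linear identities when $W$ is finite and $n\ge2$, nor the nonlinear ones when $\overline W$ is finite. Proposition \ref{global} remains valid in these cases and restricts the leading terms. We also make no claim about relations that hold only on the small phase space, or about Frobenius manifolds that are not semisimple.

\end{document}
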